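# Trace bounds and local solvability under condition (Ψ) with a loss of 5/4 derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound uniformly, with a loss of 1/4 of a derivative, the traces of solutions of first order pseudodifferential evolution equations that satisfy the Nirenberg–Treves sign condition. It follows that every classical operator of principal type satisfying condition (Ψ) is locally solvable with a loss of 5/4 derivatives. The best loss previously known was 3/2, and the loss 1 is false in general.

## Introduction

If a function of Hardy class is holomorphic in a horizontal strip, its $L^2$ norms on horizontal lines are bounded by its norms on the two edges. Berhanu and Hounie [BH, Theorem 3.1] showed that a local $L^p$ version of this fact survives when the Cauchy–Riemann operator is replaced by any smooth, locally solvable planar vector field, however degenerate. Their hypothesis is a sign condition, and it makes sense for every operator
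$$L=\partial_t-q^w(t,x,D_x)-r^w(t,x,D_x),\qquad (t,x)\in\mathbb R\times\mathbb R^n,$$
where $q$ is real and of order one, $r$ has order zero, and $w$ denotes Weyl quantization. The condition is
$$q(t,x,\xi)>0,\quad t'>t\quad\Longrightarrow\quad q(t',x,\xi)\ge0.\tag{0.1}$$
Microlocally, the adjoint of any operator of principal type satisfying condition (Ψ) reduces to such an $L$. This leads to two questions:

1. In which norm are the traces $u(t,\cdot)$ controlled by the end values of $u$ and by $Lu$?
2. How many derivatives are lost, compared with the elliptic case, in solving an equation of principal type under condition (Ψ)?

Nirenberg and Treves [NT] conjectured in 1970 that (Ψ) characterizes local solvability. Its necessity is due to Moyer and Hörmander [H, §26.4]. Solvability with a loss of one derivative was proved for differential operators in [NT] and by Beals and Fefferman [BF], and in dimension two by Lerner [L1]. Lerner [L2] then showed that the loss 1 fails in general. Dencker [D1] proved the conjecture with a loss of 2. The loss was lowered to $3/2+\epsilon$ by Dencker and to $3/2$ by Lerner [L3]; see also [D2], [L4]. To our knowledge, 3/2 has not been improved since 2006.

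Theorem 1.1 below bounds the traces in $H^{-1/4}$, and Theorem 4.1 gives local solvability with a loss of $5/4$. Neither assumes anything about the geometry of the set where $q$ changes sign. We do not reach the loss $1+\epsilon$, which is the natural candidate for the optimal result.

The proof uses a multiplier that increases with $t$ and has the sign of $q$, an idea that goes back to [NT] and [BF]. As in Lerner's work, we obtain monotonicity from a positive quantization. As in Dencker's, we gain positivity by perturbing the multiplier with a small weight. Two features are different.

- Our multiplier is bounded, and its square is controlled by the energy that it produces. This halves the excess loss.
- Our weight is a flatness number of the set where $q$ is positive, in the spirit of Jones [J]. Its increments in $t$ are automatically dominated by those of the multiplier. This removes the need for the time dependent metrics of [D1] and [L3].

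No result of those two papers is used.

In section 1 we state the trace theorem and reduce it to the existence of two multipliers. Section 2 studies the flatness numbers, and section 3 constructs the multipliers. Section 4 contains the application to local solvability.

## 1. A theorem on traces

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm, $\|\cdot\|_{(s)}$ for the $H^s$ norm, and $S^m=S^m_{1,0}(\mathbb R^n\times\mathbb R^n)$.

**Theorem 1.1.** *Let $q\in C([-1,1];S^1)$ be real and satisfy (0.1), and let $r\in C([-1,1];S^0)$. There are $T_0,C>0$ such that, for $0<T\le T_0$ and $u\in C^1([-T,T];H^\infty)$,*
$$\sup_{|t|\le T}\|u(t)\|_{(-1/4)}\le C\Big(\|u(-T)\|+\|u(T)\|+\int_{-T}^T\|Lu\|\,dt\Big).\tag{1.1}$$
*More generally, for real $\chi(x,\xi)\in S^0$, and with $C$ depending on $\chi$,*
$$\begin{aligned}\sup_{|t|\le T}\|\chi^wu(t)\|_{(-1/4)}\le C\Big(&\|u(-T)\|+\|u(T)\|+\int_{-T}^T\big(\|\chi^wLu\|+\|Lu\|_{(-1)}\big)dt\\&+\Big(\int_{-T}^T\|u\|_{(-1/4)}^2dt\Big)^{1/2}\Big).\end{aligned}\tag{1.2}$$

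**Example 1.1.** For the vector field $\partial_t+iA(t,x)\partial_x$ with $A$ real, we have $q=A\xi$. Condition (0.1) says that no function $A(\cdot,x)$ changes sign. This is the condition of [BH], and in this case there is no loss.

**Example 1.2.** Condition (0.1) holds for $q=AB$ if $A\ge0$ has order zero and $B$ is real, of order one and nondecreasing in $t$. Here the set where $q$ changes sign may move. Because of [L2], the $H^{-1/4}$ norm in (1.1) cannot be replaced by the $L^2$ norm for general $q$.

At frequency $N^2$, after a symplectic dilation, $q$ satisfies
$$|\partial_X^\alpha q(t,X)|\le C_\alpha N^{2-|\alpha|},\qquad X=(x,\xi).\tag{1.3}$$
The main step is the following result, proved in sections 2 and 3.

**Proposition 1.2.** *Let $N\ge1$, and let $q$ be real and satisfy (0.1) and (1.3). There are selfadjoint operators $M_0(t),M_1(t)$ such that, with*
$$\mathcal E_t(u)=\big((M_1(t)-M_0(t))u,u\big),$$
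*the following hold for $i=0,1$:*

*(a) $\|M_i(t)\|\le C$, and $M_i(t)\le M_i(t')$ for $t\le t'$;*

*(b) $\|M_i(t)u\|^2+N^{-1}\|u\|^2\le C\mathcal E_t(u)$;*

*(c) $\operatorname{Re}(q^w(t)u,M_i(t)u)\ge-C\mathcal E_t(u)$;*

*(d) $\|[M_i(t),a^w]\|\le C/N$ if $a$ is bounded and $|\partial^\alpha a|\le C_\alpha/N$ for $\alpha\neq0$.*

*The constant $C$ depends only on $n$ and the $C_\alpha$.*

**Lemma 1.3.** *Let $q$ be as in Proposition 1.2, and let $|\partial_X^\alpha r|+|\partial_X^\alpha\chi|\le C_\alpha N^{-|\alpha|}$. Assume that $\chi$ is real and independent of $t$, and that $q,r$ are continuous in $t$ in these symbol classes. There are $T_0,C$, independent of $N$, such that for $T\le T_0$ and $u\in C^1([-T,T];L^2)$,*
$$\begin{aligned}N^{-1}\sup_t\|\chi^wu\|^2\le C\Big(&\|u(-T)\|^2+\|u(T)\|^2+N^{-1}\int\|u\|^2dt\\&+\Big(\int\big(\|\chi^wLu\|+N^{-2}\|Lu\|\big)dt\Big)^2\Big).\end{aligned}\tag{1.4}$$

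*Proof.* Put $\chi_t=\chi\exp(-\int_0^t\operatorname{Re}r)$ and $v=\chi_t^wu$. The symbolic calculus gives
$$v'=q^wv+i\gamma_t^wu+\chi_t^wLu+O(N^{-2})u,\qquad \gamma_t=\chi_t\operatorname{Im}r-\{\chi_t,q\},$$
where $O(N^{-2})$ refers to the operator norm. The real symbols $\gamma_t$ and $\chi_t$ satisfy the hypothesis of (d). Hence $\chi_t^wM_i\gamma_t^w$ differs from its adjoint by $O(N^{-1})$, and
$$|\operatorname{Re}(i\gamma_t^wu,M_iv)|\le CN^{-1}\|u\|^2.$$
Let $S=\sup_t\mathcal E_t(v(t))$, which is finite. By (b) and (c),
$$2\operatorname{Re}(v',M_iv)\ge-f(t),\qquad f=C\big(S+S^{1/2}\|\chi_t^wLu\|+N^{-1}\|u\|^2\big).$$
Set $H_i(t)=(M_i(t)v(t),v(t))$. By (a), uniformly for $t<t'$,
$$H_i(t')-H_i(t)\ge(M_i(t)v(t'),v(t'))-H_i(t)\ge-(t'-t)f(t)-o(t'-t).$$
Summing over fine partitions, we get $H_i(t')-H_i(t)\ge-\int_t^{t'}f$. Thus, for every $t$,
$$\mathcal E_t(v(t))=H_1(t)-H_0(t)\le H_1(T)-H_0(-T)+\int_{-T}^Tf.$$
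For small $T$ this gives
$$S\le C\Big(\|u(-T)\|^2+\|u(T)\|^2+\Big(\int\|\chi_t^wLu\|dt\Big)^2+N^{-1}\int\|u\|^2dt\Big).$$
By (b), $N^{-1}\sup\|v\|^2\le CS$.

Each of $\chi^w$ and $\chi_t^w$ is a bounded operator times the other, modulo $O(N^{-2})$. We therefore obtain (1.4) with an extra term $CN^{-5}\sup\|u\|^2$ on the right. That term is bounded by the others, because $\|u'\|\le\|Lu\|+CN^2\|u\|$. ∎

*Proof of Theorem 1.1.* Let $1=\sum\psi_j(\xi)^2$ be a dyadic partition of unity. Let $\psi_j',\psi_j''$ be nonnegative dyadic cutoffs, each equal to 1 near the support of the preceding one. Put
$$u_j=\psi_j'(D)u,\qquad L_j=\partial_t-(\psi_j''(q+r))^w.$$
After the dilation $x\mapsto2^{j/2}x$, Lemma 1.3 applies to $L_j$, $u_j$ and the cutoff $\psi_j\chi$, with $N=2^{j/2}$. For each $t$, the calculus gives
$$\|\chi^wu\|_{(-1/4)}^2\le C\sum_j2^{-j/2}\|(\psi_j\chi)^wu_j\|^2+C\|u\|_{(-5/4)}^2,$$
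$$\sum_j\Big(\|(\psi_j\chi)^wL_ju_j\|^2+2^{-2j}\|L_ju_j\|^2\Big)\le C\big(\|\chi^wLu\|^2+\|Lu\|_{(-1)}^2+\|u\|_{(-1)}^2\big).$$
Sum (1.4) over $j$ and use Minkowski's inequality. The remaining term $\sup_t\|u\|_{(-5/4)}$ is controlled by integrating
$$\|u'\|_{(-5/4)}\le\|Lu\|_{(-1)}+C\|u\|_{(-1/4)}.$$
This proves (1.2). For $\chi=1$ and small $T$, the last term of (1.2) is absorbed on the left, which gives (1.1). ∎

## 2. The flatness of the sign of $q$

In this section and the next, $d=2n$ and $a^w$ means $a^w(x,hD)$. The number $h\in(0,1]$ will be fixed at the end, in terms of $n$ and the $C_\alpha$. Until then, no constant depends on $h$.

This change is harmless. The symbol $q_1(X)=hq(X/\sqrt h)$ satisfies (1.3) with $N\sqrt h$ in place of $N$, and the original operator is unitarily equivalent to $h^{-1}q_1^w$. We may also assume that $N$ exceeds any given constant, since for bounded $N$ we can take $M_0=0$ and $M_1=I$.

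### A. Weights

A *weight* is a positive Borel function $\rho$ on $\mathbb R^d$ with $\rho(X+Y)\le C\rho(X)\langle Y\rangle^k$ for some $C,k$. We write $a\in S(\rho)$ if $|\partial^\alpha a|\le C'_\alpha\rho$ for all $\alpha$. All such constants are understood to be uniform in $t$, $N$, $h$ and any base point.

Let $\phi_X$ be the normalized Gaussian coherent state centered at $X$, and put
$$\tilde u(X)=(2\pi h)^{-n/2}(u,\phi_X),\qquad[u]_\rho^2=\int\rho\,|\tilde u|^2dX.$$
Thus $[u]_1=\|u\|$. We use the following standard facts about the Weyl product $\#$; see [Z, Chapters 4 and 13] or [L4, Chapter 2].

**Lemma 2.1.**

*(i) If $a\in S(\rho_1)$ and $b\in S(\rho_2)$, then $a\#b\in S(\rho_1\rho_2)$. If $\nabla a\in S(\rho_1)$ and $\nabla b\in S(\rho_2)$, then $a\#b-ab\in hS(\rho_1\rho_2)$.*

*(ii) If $p$ is affine, then $p\#b=pb+\frac h{2i}\{p,b\}$. For two functions of the same real affine function, $\#$ is the pointwise product.*

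*(iii) If $a\in S(\rho_1)$, then*
$$\int\rho_2\,|\widetilde{a^wu}-a\tilde u|^2dX\le Ch\,[u]^2_{\rho_1^2\rho_2}.$$

Part (iii) is Schur's test applied to the bound, valid for every $l$,
$$|((a-a(X))^w\phi_Y,\phi_X)|\le C_lh^{1/2}\rho_1(X)\langle(X-Y)/\sqrt h\rangle^{-l}.$$
It implies, for $a\in S(\rho_1)$,
$$[a^wu]_{\rho_2}\le C[u]_{\rho_1^2\rho_2},\qquad\Big|(a^wu,u)-\int a|\tilde u|^2\Big|\le Ch^{1/2}[u]_{\rho_1}^2.\tag{2.1}$$

### B. Comparison with half-spaces

Let $\sigma(t,X)=1$ if $q(t',X)>0$ for some $t'\le t$, and let $\sigma(t,X)=-1$ otherwise. Then $\sigma$ is nondecreasing in $t$, and $\sigma q=|q|$ by (0.1). Put
$$K=d+4,\qquad k(Y)=c\langle Y\rangle^{-K}\ \text{ with }\int k=1,\qquad g=\sigma*k.$$
We omit $t$ when it is fixed.

The letter $\ell$ always denotes a real affine function with $|\nabla\ell|=1$. We have $(\operatorname{sgn}\ell)*k=F(\ell)$, where $F$ is odd, $F'(z)=c'\langle z\rangle^{-5}$ and $F(+\infty)=1$. Define
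$$\varepsilon(X,\ell)=N^{-1}+\int|\sigma(Y)-\operatorname{sgn}\ell(Y)|\,k(X-Y)\,dY,$$
$$\beta(X)=\inf_\ell\varepsilon(X,\ell),\qquad\mu(X)=\min\Big\{1,\ \inf_\ell\langle\ell(X)\rangle^{K+2}\varepsilon(X,\ell)\Big\},$$
$$\omega=1+|q|+|\nabla q|,\qquad\Sigma=\{|g|\le1/2\}.$$

Thus $\beta(X)$ is small when $\sigma$ looks near $X$ like the sign function of a half-space, or like a constant. The number $\mu(X)$ is small only if the boundary of that half-space is not too far away. When $\mu(X)<1$, a *model at $X$* is an $\ell$ such that
$$\langle\ell(X)\rangle^{K+2}\varepsilon(X,\ell)\le2\mu(X).$$

The functions $\beta,\mu,\omega$ are weights. We have $N^{-1}\le\beta\le2\mu$, $g\in S(1)$ and $q\in S(\omega)$. Since $|\partial^\alpha k|\le C_\alpha'k$,
$$g-F(\ell)\in S\big(\varepsilon(X,\ell)\langle\cdot-X\rangle^K\big)\quad\text{for all }X,\ell.\tag{2.2}$$

Let $\Delta$ denote the increment from $t$ to $t'\ge t$. Since $\Delta\sigma\ge0$, the function $\Delta g=\Delta\sigma*k$ is either zero or a weight, and
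$$\Delta g\in S(\Delta g),\qquad|\Delta\beta|\le\Delta g.\tag{2.3}$$
The last inequality holds because $|\Delta\varepsilon(X,\ell)|\le\Delta g(X)$ for each $\ell$.

**Lemma 2.2.** *We have $\beta\le C(\omega^{-1}+N^{-1})$. On $\Sigma$ we have $\mu\le C\beta$ and $\omega\beta\le C$.*

*Proof.* Fix $X$, and put $q_0=q(X)$ and $v=\nabla q(X)$. Since $q''$ is bounded,
$$\sigma(X+Y)=\operatorname{sgn}(q_0+v\cdot Y)\quad\text{unless}\quad|q_0+v\cdot Y|\le C|Y|^2.$$
In a ball $|Y|\le R$ with $R\ge1$, the exceptional set has measure at most $CR^{d+1}/(1+|v|)$. It is empty unless $\omega(X)\le C(1+|v|)R^2$. Its measure is therefore at most $CR^{d+3}/\omega(X)$.

Summing over dyadic $R$ proves the first assertion. It also shows that
$$g(X)=F(q_0/|v|)+O(1/\omega(X)).$$
If $v=0$, these statements are obtained by letting the hyperplane go to infinity.

If $X\in\Sigma$ and $\omega(X)$ is large, it follows that $|q_0|\le C|v|$. Hence $\omega\le CN$ on $\Sigma$, and so $\omega\beta\le C$ there.

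Finally, suppose that $X\in\Sigma$ and $\beta(X)\le1/8$. Choose $\ell$ with $\varepsilon(X,\ell)\le2\beta(X)$. Then $|F(\ell(X))|\le3/4$, so $|\ell(X)|\le C$ and $\mu(X)\le C\beta(X)$. If $\beta(X)>1/8$, this last bound is trivial. ∎

Let $B=B(X,d)$ and $B'=B(X,2d)$. For real affine $p$, write $|p|_X=|p(X)|+|\nabla p|$ and $p_-=\max(-p,0)$. Let $\lambda$ be either $1$ or $|\ell|/\langle\ell(X)\rangle$. Then
$$\int_{B'}\lambda|p|\asymp|p|_X,\qquad\text{and}\qquad\int_{B'}\lambda p_-\le c_0|p|_X\ \Longrightarrow\ p\ge c_0|p|_X\text{ on }B,\tag{2.4}$$
where $c_0>0$ depends only on $d$. Both statements follow by compactness. For the second, note that a nonzero affine function which is nonnegative on $B'$ cannot vanish on $\overline B$.

**Lemma 2.3.** *There are $\eta_0,c,C>0$ with the following property. Suppose that $\mu(X)\le\eta_0$. Let $\ell$ be a model at $X$, and put $D=\langle\ell(X)\rangle$. Then there is a real affine function $p$ such that:*

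*(i) $q-\ell p\in S\big(\omega(X)\mu(X)\langle\cdot-X\rangle^3\big)$;*

*(ii) $D|p|_X\le C\omega(X)$, and either $\omega(X)\le C$ or $Dp\ge c\,\omega(X)$ on $B$;*

*(iii) $|\{p,\ell\}|\le C$, and if $\ell',p'$ are chosen in the same way at a point $X'$ with $|X-X'|\le2d$, then*
$$|\{p,\ell\}-\{p',\ell'\}|\le C\mu(X).$$

*Proof.* In this proof, $\omega,\mu,\varepsilon$ denote the values at $X$. Let $\nu=\nabla\ell$, and let $Z$ be the projection of $X$ on $\{\ell=0\}$. Write points as $Z+y+z\nu$ with $y\perp\nu$, so that $\ell=z$. Let $q_2$ be the second order Taylor polynomial of $q$ at $X$. Define $p$ by
$$q_2=\ell p+q_2(Z+y).$$
By (1.3), $q-q_2\in S(N^{-1}\langle\cdot-X\rangle^3)$.

(i) On the cylinder $|y|\le1$, $|z|\le1$, we have $|q|+|\nabla q|\le C\omega D^2$. The part of the cylinder where $\sigma\neq\operatorname{sgn}\ell$ has measure at most $C\varepsilon D^K$.

For fixed $y$, the function $q$ has a constant nonzero sign on the segment
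$$|z|<c|q(Z+y)|/(\omega D^2).$$
On half of this segment, $\sigma\ne\operatorname{sgn}\ell$. Consequently
$$\int_{|y|\le1}|q(Z+y)|\,dy\le C\omega\varepsilon D^{K+2}\le C\omega\mu.$$
On the cylinder we also have $|q-q_2|\le CD^3/N\le C\mu$. So the coefficients of the quadratic polynomial $q_2(Z+y)$ are $O(\omega\mu)$. Since $|y|$ is at most the distance from the point to $X$, (i) follows.

(ii) We have $\sigma q=|q|$ and $\int_{B'}|\sigma-\operatorname{sgn}\ell|\le C\mu$. Together with (i), this shows that both $\int_{B'}|\ell||p|$ and $\int_{B'}|\ell|p$ equal $\int_{B'}|q|+O(\omega\mu)$. Since $q''$ is bounded,
$$c\omega-C\le\int_{B'}|q|\le C\omega.$$
By (2.4), $D|p|_X\le C\omega$. If $\omega$ is large and $\eta_0$ is small, we also have $D|p|_X\ge c\omega$, while $\int_{B'}|\ell|p_-\le C\eta_0\omega$. The second part of (2.4) completes the proof of (ii).

(iii) Let $J$ be the symplectic matrix, with its sign chosen so that $\{p,\ell\}=\nabla p\cdot J\nu$. Since $J\nu\perp\nu$, differentiating the definition of $p$ twice gives
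$$\{p,\ell\}=q''(X)(\nu,J\nu).$$
This is bounded, and $|q''(X)-q''(X')|\le C/N\le C\mu$.

It remains to compare the normals. Since $\mu(X)\asymp\mu(X')$, we may assume by symmetry that $D\le\langle\ell'(X')\rangle$. In the unit ball about $Z$, the set where $\operatorname{sgn}\ell\neq\operatorname{sgn}\ell'$ has measure at most
$$CD^K\big(\varepsilon(X,\ell)+\varepsilon(X',\ell')\big)\le C\mu.$$
Since $\ell(Z)=0$, this measure is at least $c|\nu-\nabla\ell'|$. This proves (iii). ∎

## 3. End of the proof of Theorem 1.1

It remains to prove Proposition 1.2. Let $\varphi\ge0$ be a test function supported in $B(0,d)$ whose translates $\varphi_j=\varphi(\cdot-X_j)$, $X_j\in\mathbb Z^d$, add up to 1. Put $b=\beta*\varphi$. Then $b\in S(\beta)$ and $b\ge c\beta$, and $\Delta b\in S(\Delta g)$ by (2.3).

The multipliers are the operators with the real symbols
$$M_0=g,\qquad M_1=g+\theta(g^2+b).$$
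We fix $\theta\in(0,1/4]$ so small that
$$|M_1-g|\le1/4,\qquad\Delta M_1\ge\Delta g/2.$$
This is possible because $|\Delta(g^2+b)|\le C\Delta g$. Below, $M$ denotes either symbol.

### A. Monotonicity and the energy

Since $M\in S(1)$, the bound in (a) and property (d) follow from Lemma 2.1. We have $\Delta M\in S(\Delta g)$ and $\Delta M\ge\Delta g/2$. By (2.1), $(\Delta M)^w\ge0$ for small $h$. This proves (a).

Outside $\Sigma$ we have $|M|\ge1/4$. Lemma 2.1(iii) therefore gives, for a weight $\rho$ and for $h$ small in terms of its constants,
$$[u]_\rho^2\le C[M^wu]_\rho^2+C\int_\Sigma\rho\,|\tilde u|^2.\tag{3.1}$$
Taking $\rho=\mu$ and using Lemma 2.2, we get
$$[u]_\mu^2\le C\big(\|M^wu\|^2+[u]_\beta^2\big).\tag{3.2}$$

Next we claim that
$$g\#g-g^2\in hS(\mu).\tag{3.3}$$
At a point where $\mu(X)=1$, the required bounds follow from $g\in S(1)$. At any other point, take a model $\ell$ and write $g=F(\ell)+e$. By (2.2), $e\in S(\mu(X)\langle\cdot-X\rangle^K)$. Since $F(\ell)\#F(\ell)=F(\ell)^2$, Lemma 2.1(i) gives
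$$g\#g-g^2\in hS\big(\mu(X)\langle\cdot-X\rangle^K\big).$$
Evaluating the derivatives at $X$ proves (3.3).

By (3.3) and (2.1),
$$\theta^{-1}\mathcal E_t(u)=((g^2+b)^wu,u)\ge\|g^wu\|^2+(c-Ch^{1/2})[u]_\beta^2-Ch[u]_\mu^2.$$
Using (3.2) with $M=g$, we conclude that for small $h$,
$$\|g^wu\|^2+[u]_\mu^2\le C\mathcal E_t(u).\tag{3.4}$$
Now $M_1-g-\theta\,g\#g\in S(\mu)$ and $1/(2N)\le\mu\le1$. So (3.4) implies (b).

### B. Division by the multiplier

For $0<\eta\le\eta_0$, put $\mu_\eta=\min(\mu,\eta)$. This is a weight with constants independent of $\eta$. In what follows, only constants marked with the subscript $\eta$ may depend on $\eta$.

**Lemma 3.1.** *If $\eta$ is small and $N$ is large in terms of $\eta$, then*
$$q=A\#M+i\gamma+e_1+e_2,$$
*where $\gamma$ is real and bounded, and*
$$A\in S(\omega),\qquad\operatorname{Re}A\ge(c-Ch)\omega-C_\eta,$$
$$\nabla\gamma\in C_\eta S(\mu),\qquad e_1\in S(\omega\mu_\eta),\qquad e_2\in C_\eta S(\mu).$$

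*Proof.* Write $M=g+\vartheta(g^2+b)$, with $\vartheta\in\{0,\theta\}$. Put
$$\Phi=F+\vartheta F^2,\qquad G(z)=z/\Phi(z).$$
Then $G$ is smooth, $G(z)\asymp\langle z\rangle$, and its derivatives of positive order are bounded. By (2.2) and the definition of $\beta$,
$$M-\Phi(\ell)\in S\big(\varepsilon(X,\ell)\langle\cdot-X\rangle^K\big)\quad\text{for all }X,\ell.\tag{3.5}$$

Let $R$ be a large number, to be chosen in terms of $\eta$, and assume $N\ge R$. Write $\omega_j=\omega(X_j)$ and $\rho_j=\langle\cdot-X_j\rangle$. For each $j$ we construct a decomposition
$$q=A_j\#M+ic_j+r_j,\qquad c_j\in\mathbb R,\qquad A_j\in S(\omega_j\rho_j^2).\tag{3.6}$$

*Type I: $\mu(X_j)\le\eta$.* Take $\ell,p$ from Lemma 2.3 at $X_j$, and set
$$A_j=p\#G(\ell),\qquad c_j=\tfrac h2\{p,\ell\}.$$
By Lemma 2.1(ii),
$$A_j\#\Phi(\ell)=p\#\ell=p\ell-ic_j.$$
So (3.6) holds with
$$r_j=(q-\ell p)-A_j\#(M-\Phi(\ell)).$$
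The bound on $A_j$ follows from Lemma 2.3(ii). Lemma 2.3(i) and (3.5) give
$$r_j\in S\big(\omega_j\mu_\eta(X_j)\rho_j^{K+3}\big).\tag{3.7}$$
Finally, Lemma 2.3(ii) gives $\operatorname{Re}A_j=pG(\ell)\ge c\omega_j-C$ on the support of $\varphi_j$.

*Type II: $\mu(X_j)>\eta$ and $\omega_j>R$.* By Lemma 2.2, there is an $\ell$ with $\varepsilon(X_j,\ell)\le C/R$. Since $\mu(X_j)>\eta$, it satisfies
$$\langle\ell(X_j)\rangle^{K+2}\ge c\eta R.$$
Let $\sigma_j=\operatorname{sgn}\ell(X_j)$. If $R$ is large enough in terms of $\eta$, then
$$N^{-1}+\int|\sigma(Y)-\sigma_j|\,k(X_j-Y)\,dY\le\eta.\tag{3.8}$$
As in (3.5), it follows that $M-(\sigma_j+\vartheta)\in S(\eta\rho_j^K)$. Set
$$A_j=q/(\sigma_j+\vartheta),\qquad c_j=0.$$
Then (3.6) and (3.7) hold.

To check positivity, let $p$ be the linearization of $\sigma_jq$ at $X_j$. On $B(X_j,2d)$ we have $p\ge-C$ wherever $\sigma=\sigma_j$. By (3.8), the integral of $p_-$ over this ball is at most $C(1+\eta\omega_j)$. Also $|p|_{X_j}=\omega_j-1$. For small $\eta$ and large $R$, (2.4) gives $A_j\ge c\omega_j-C$ on the support of $\varphi_j$.

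*Type III: $\mu(X_j)>\eta$ and $\omega_j\le R$.* Set $A_j=0$, $c_j=0$ and $r_j=q$. Then
$$r_j\in C_\eta S(\mu(X_j)\rho_j^2),\qquad A_j\ge c\omega_j-C_\eta.$$

Now apply $\varphi_j\#$ to (3.6) and sum over $j$. We obtain the stated decomposition, with
$$A=\sum_j\varphi_j\#A_j,\qquad\gamma=\sum_jc_j\varphi_j,$$
$$e_1=\sum_{\text{types I, II}}\varphi_j\#r_j,\qquad e_2=\sum_{\text{type III}}\varphi_j\#r_j.$$
We have $\varphi_j\in S(\rho_j^{-l})$ for every $l$, and $\omega,\mu,\mu_\eta$ are weights. So Lemma 2.1(i) gives the stated classes of $A$, $e_1$ and $e_2$. It also gives
$$A-\sum_j\varphi_jA_j\in hS(\omega),$$
which proves the lower bound for $\operatorname{Re}A$.

It remains to estimate $\gamma$, which is bounded by Lemma 2.3(iii). Fix $X$. Suppose first that every $j$ with $|X-X_j|\le d$ is of type I. The corresponding $c_j$ then differ from one another by $O(\mu(X))$. Since $\sum\varphi_j=1$, all derivatives of $\gamma$ of positive order are $O(\mu(X))$ at $X$. In the remaining case $\mu(X)\ge c\eta$, and these derivatives are at most $C_\eta\mu(X)$. ∎

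### C. The lower bound

We now prove (c). Put $v=M^wu$. By Lemma 3.1,
$$\operatorname{Re}(q^wu,v)=\operatorname{Re}(A^wv,v)+\operatorname{Re}(i\gamma^wu,v)+\operatorname{Re}(e_1^wu,v)+\operatorname{Re}(e_2^wu,v).$$
We estimate the four terms.

By (2.1),
$$\operatorname{Re}(A^wv,v)\ge(c-Ch^{1/2})[v]_\omega^2-C_\eta\|v\|^2.$$

The operators $\gamma^w$ and $M^w$ are selfadjoint, so the second term is a commutator. Lemma 2.1(i) gives $M\#\gamma-\gamma\#M\in C_\eta S(\mu)$. Hence
$$|\operatorname{Re}(i\gamma^wu,v)|\le C_\eta[u]_\mu^2.$$

The fourth term is at most $C_\eta[u]_\mu\|v\|$ in absolute value.

For the third term, (2.1) gives
$$|(e_1^wu,v)|\le C[u]_{\omega\mu_\eta^2}[v]_\omega.$$
Everywhere $\omega\mu_\eta^2\le\eta^2\omega$. On $\Sigma$, Lemma 2.2 gives $\omega\mu_\eta^2\le C\omega\beta^2\le C\beta$. Thus (3.1) yields
$$|(e_1^wu,v)|\le C\big(\eta[v]_\omega+[u]_\beta\big)[v]_\omega.$$

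Fix $\eta$ small, and then fix $h$ small. The positive multiple of $[v]_\omega^2$ absorbs the errors that contain $[v]_\omega$, and we are left with
$$\operatorname{Re}(q^wu,M^wu)\ge-C\big(\|M^wu\|^2+[u]_\mu^2\big).$$
By (b) and (3.4), the right side is at least $-C\mathcal E_t(u)$. This proves Proposition 1.2, and with it Theorem 1.1. ∎

**Remark.** The term $g^2$ in $M_1$ is what gives $\|M_iu\|^2\le C\mathcal E_t(u)$. Without this inequality, the pairing $(Lu,M_iu)$ would only be bounded by $C\|Lu\|\|u\|$. The same argument would then lose $N$ instead of $N^{1/2}$, which corresponds to the exponent $3/2$.

## 4. An application to local solvability

We return to the usual quantization. Let $P$ be a properly supported classical pseudodifferential operator of order $m$ in an open set $\Omega\subset\mathbb R^{n+1}$, with principal symbol $p(y,\zeta)$.

We say that $P$ is of *principal type* if $\partial_\zeta p\neq0$ wherever $p=0$ and $\zeta\ne0$. It satisfies *condition (Ψ)* if there is no homogeneous function $e$ such that $\operatorname{Im}(ep)$ changes sign from $-$ to $+$ along an oriented null bicharacteristic of $\operatorname{Re}(ep)$ on which $e\neq0$ [H, Definition 26.4.6].

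**Theorem 4.1.** *Suppose that $P$ is of principal type and satisfies condition (Ψ). For every $y_0\in\Omega$ and $s\in\mathbb R$ there is a neighborhood $V$ of $y_0$ with the following property. For every $f\in H^s(\mathbb R^{n+1})$, the equation $Pu=f$ holds in $V$ for some compactly supported*
$$u\in H^{s+m-5/4}.$$

*Proof.* Take $y_0=0$. Let $\Lambda_a$ denote a properly supported elliptic operator with principal symbol $|\zeta|^a$, and let $\Lambda'$ be a parametrix of $\Lambda_{1/4-s}$. Then
$$\mathcal P=\Lambda_{5/4-s-m}P^*\Lambda'$$
has order one and principal symbol $|\zeta|^{1-m}\bar p$.

*Step 1: a microlocal estimate.* We claim that each $\zeta_0\neq0$ admits an operator $A$ of order zero, elliptic at $(0,\zeta_0)$, such that
$$\|Au\|_{(-1/4)}\le C\|\mathcal Pu\|+CT^{1/2}\|u\|_{(-1/4)}+C_T\|u\|_{(-1)}\tag{4.1}$$
for small $T$ and all smooth $u$ supported in $|y|\le T/2$. Here $C$ is independent of $T$.

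This is clear if $p(0,\zeta_0)\ne0$. Otherwise, rotate the coordinates $y=(t,x)$, $\zeta=(\tau,\xi)$ so that $\partial_\tau p(0,\zeta_0)\neq0$. Euler's identity shows that $\xi_0\neq0$.

Apply the Malgrange preparation and division theorems [H, §7.5] to the first two terms of the symbol. They give an elliptic operator $E$ of order zero such that, microlocally near $(0,\zeta_0)$ and modulo order $-1$,
$$E\mathcal P=L:=\partial_t+ia^w-q^w-r^w.$$
Here $a,q$ are real and of order one, $r$ has order zero, and none of them depends on $\tau$.

Extend $a$ to a real symbol with compact support in $x$, homogeneous for large $|\xi|$, and let $\kappa_t$ be its Hamilton flow. Since $\tau+a-iq$ is a nonvanishing homogeneous multiple of $p$, condition (Ψ) says that $q\circ\kappa_t$ satisfies (0.1) near $(0,0,\xi_0)$. Multiply $q\circ\kappa_t$ by nonnegative cutoffs in $t$ and in $(x,\xi)$. We may then assume that (0.1) holds everywhere, with $L$ unchanged in a smaller conic neighborhood at large frequencies. Extend $r$ by a cutoff as well.

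Let $U(t)$ be the unitary propagator of $\partial_t+ia^w$. It is bounded on every Sobolev space. By Egorov's theorem [H, §23.1],
$$U^{-1}LU=\partial_t-(q\circ\kappa_t)^w-\tilde r^w,\qquad\tilde r\in C([-1,1];S^0).$$
So Theorem 1.1 applies to $U^{-1}LU$.

Let $\chi(x,\xi)$ be a real cutoff to a small conic neighborhood of $(0,\xi_0)$, elliptic there. Put $X_t=U(t)\chi^wU(t)^{-1}$. This is a pseudodifferential operator in $x$, microsupported in $\kappa_t(\operatorname{supp}\chi)$.

Choose a properly supported operator $\Theta$ of order zero, microsupported where $E\mathcal P=L$ modulo order $-1$ and $|\tau|\le C|\xi|$. We choose it so that its full symbol equals 1, at large frequencies, near the set
$$|t|\le t_1,\qquad(x,\xi)\in\kappa_t(\operatorname{supp}\chi),\qquad|\tau+a|\le c|\xi|,$$
for some small $t_1,c>0$. Products of $\Theta$ with operators in $x$ are pseudodifferential operators in $y$ [H, Theorem 18.1.35].

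Put $u_1=\Theta u$, and let $T<t_1$. For $|t|\le T$, the operator $X_t[L,\Theta]$ has order zero and is microsupported where $\tau+a\neq0$. The operator $\mathcal P$ is elliptic there. Therefore
$$\int_{-T}^T\big(\|X_tLu_1\|^2+\|Lu_1\|_{(-1)}^2\big)dt\le C\big(\|\mathcal Pu\|^2+\|u\|_{(-1)}^2\big),$$
$$\int_{-T}^T\|u_1\|_{(-1/4)}^2\,dt\le C\|u\|_{(-1/4)}^2.$$
The norms on the left are taken in $x$, and those on the right in $y$.

By pseudolocality, $\|u_1(\pm T)\|\le C_T\|u\|_{(-1)}$. The $L^2$ norm of $X_tu_1$ over $|t|\ge T$ obeys the same bound. Now apply (1.2) to $U^{-1}u_1$, square, and integrate over $|t|\le T$. This gives (4.1) with $A=X_t\Theta$.

*Step 2: the local estimate.* Finitely many of the operators $A$ form an elliptic system near $0$. Add the corresponding estimates (4.1), and fix $T$ so small that the terms containing $T^{1/2}$ are absorbed. For $u$ supported near $0$ we obtain
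$$\|u\|_{(-1/4)}\le C\big(\|\mathcal Pu\|+\|u\|_{(-1)}\big).$$
Apply this to a cutoff of $\Lambda_{1/4-s}v$, where $v$ is supported in a smaller ball. The cutoff contributes only smoothing terms, so
$$\|v\|_{(-s)}\le C\big(\|P^*v\|_{(5/4-s-m)}+\|v\|_{(-s-3/4)}\big).\tag{4.2}$$

The last term can be dropped if the ball is small enough. Otherwise there would be functions $v_j$, with supports shrinking to $0$, such that
$$\|v_j\|_{(-s)}=1,\qquad\|P^*v_j\|_{(5/4-s-m)}\to0.$$
By Rellich's theorem and (4.2), a subsequence would converge in $H^{-s-3/4}$ to some $v\neq0$, supported at $0$, with $P^*v=0$. Then $\hat v$ is a nonzero polynomial. The product of its leading part with $\bar p(0,\zeta)$ must vanish, so $p(0,\cdot)\equiv0$. This contradicts the principal type assumption.

Thus, for a small ball $V$,
$$\|v\|_{(-s)}\le C\|P^*v\|_{(5/4-s-m)},\qquad v\in C_c^\infty(V).$$
By the Hahn–Banach theorem, for each $f\in H^s$ there is $u\in H^{s+m-5/4}$ with $Pu=f$ in $V$. Since $P$ is properly supported, we may multiply $u$ by a cutoff without changing $Pu$ in $V$. ∎
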